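# No invariant line fields on the wandering components of a Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yin and Zhai proved that a rational map with a Cantor Julia set carries no invariant line field. We prove that, for every rational map, the union of all wandering components of the Julia set carries no invariant line field. No assumption is made on the critical orbits, the Fatou components, or the topology of the Julia components. Consequently, the no invariant line field conjecture reduces to maps with connected Julia set.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and Fatou set $\mathcal F$. An *invariant line field* is a measurable field of tangent lines, defined on a completely invariant subset of $J$ of positive area (its *support*) and preserved almost everywhere by $Df$. Conjecturally, only flexible Lattès maps carry one. This conjecture implies density of hyperbolicity [McS].

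The map $f$ sends components of $J$ onto components of $J$. A component is *wandering* if its forward images are pairwise distinct. Let $J_w$ be the union of the wandering components. Only countably many components are not wandering, whereas a disconnected Julia set has uncountably many components.

### Previous results

- Yin and Zhai [YZ] proved that there is no invariant line field when $J$ is a Cantor set.
- Kozlovski and van Strien [KvS] excluded invariant line fields for non-renormalizable polynomials without indifferent cycles. For complex box mappings, see [KvS, CDKvS].
- Gao, Gao and Peng [GGP] excluded them for simple parabolic maps, a class of maps with a completely invariant parabolic basin.
- There are also results under expansion hypotheses, such as [Ha].

The arguments in the first three items use puzzle pieces that are topological disks. In general, a wandering component may be *buried*, that is, disjoint from the boundary of every Fatou component, and it may separate the sphere [Mc]. Zeng [Ze] recently obtained complex bounds for wandering components that are not buried, and proved that these components are points. Buried wandering components have been described under restrictions such as geometric finiteness [PT] or non-recurrence [GXY]. Whether a single wandering continuum in a rational Julia set can have positive area is posed as an open question in [Li].

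### New results

**Theorem A.** *For every rational map of degree at least two, the support of any invariant line field meets $J_w$ in a set of zero area.*

If $J$ is a Cantor set, then $J\setminus J_w$ is countable, so Theorem A contains the main theorem of [YZ]. We deduce Theorem A from a structure theorem.

**Theorem B.** *For every rational map $f$ of degree at least two there are countably many compact sets $K_i$ and integers $n_i\geq 1$, with $f^{n_i}(K_i)\subset K_i$, such that:*

1. *almost every point of $J_w$ has an iterate in $\bigcup_iK_i$;*
2. *for each $i$ there are a polynomial $P_i$ with Cantor Julia set and a quasiconformal homeomorphism $h_i$ of the sphere such that $h_i(K_i)\subset J(P_i)$ and $h_i\circ f^{n_i}=P_i\circ h_i$ on $K_i$.*

**Corollary 1.** *If every periodic component of $J$ has zero area, then $f$ carries no invariant line field. If such a map is structurally stable, it is hyperbolic.*

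**Corollary 2.** *If the no invariant line field conjecture holds for rational maps with connected Julia set, then it holds for all rational maps.*

**Corollary 3.** *The set $J_w$ has zero area for every rational map if and only if every polynomial Cantor Julia set has zero area.*

We do not decide whether these sets have zero area.

The main new step concerns the following objects. A *block* is a nonempty compact forward invariant union of Julia components. It is *minimal* if it contains no smaller block, and *aperiodic* if it contains no periodic component. A continuum $L$ is *$\varepsilon$-stable* if $\operatorname{diam}f^n(L)\le\varepsilon$ for all $n\ge0$.

**Theorem C.** *If $X$ is an aperiodic minimal block, then for some $\varepsilon>0$ every $\varepsilon$-stable continuum meeting $X$ is a point.*

### Method and inputs

Our puzzle pieces may have unbounded connectivity, and maps between them may have unbounded degree even without critical points. We therefore replace moduli of annuli by a potential $T_{P,Q}$, which is, up to normalization, the expected time for hyperbolic Brownian motion in $P$ to leave $Q$. It is invariant under unbranched coverings and satisfies a series law.

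Several ideas come from earlier work.

- Our nest is a simplified relative of the nest in [KSS]. Comparing a long pullback with a smaller one of bounded criticality is the strategy of Kahn and Lyubich [KL].
- Section 7 is close in spirit to the hyperbolic area method of Ye [Ye] and to Drach's proof of the covering lemma [Dr].
- The use of two successive first entries in Lemma 2.1(c) is standard; compare [Ze].
- Section 8 adapts Rivera-Letelier's construction of nice sets [RL]. It is related to work of Mañé [Ma] and Kato [Ka] on expansiveness and dimension.

Besides classical complex dynamics and potential theory, we use the following published theorems.

**(I)** [QY, KvS] If no component of the filled Julia set of a polynomial is both periodic and contains a critical point, then its Julia set is a Cantor set, equal to its filled Julia set.

**(II)** [YZ] A polynomial with Cantor Julia set carries no invariant line field.

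**(III)** [Mc] If $K$ is a nondegenerate Julia component of period $p$, there are a rational map $g$ and a quasiconformal homeomorphism $h$ of the sphere with $h(K)=J(g)$ and $h\circ f^p=g\circ h$ on $K$.

**Conventions.** We may assume that $J$ is disconnected, hence nowhere dense. We normalize so that $\infty\in\mathcal F$. Distances and diameters are Euclidean unless stated otherwise. Put $b=2d-2$, and let $K(x)$ be the Julia component containing $x$.

## 2. Pullbacks and conical points

A *pullback of order* $n\ge0$ of an open set $V$ is a component $W$ of $f^{-n}(V)$. Its *criticality* is the number of $i\in[0,n)$ for which $f^i(W)$ contains a critical point.

Let $E$ be a forward invariant set. An *$E$-pullback* is a pullback that meets $E$. We call $V$ *$E$-nice* if every $E$-pullback of $V$ that meets $V$ is contained in $V$. When $E=\widehat{\mathbb C}$ we say *nice*.

**Lemma 2.1.** *Let $V$ be $E$-nice.*

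*(a) Two intersecting $E$-pullbacks of $V$ are nested, the one of larger order being inside.*

*(b) Let $W$ be $V$ or an $E$-pullback of $V$, and let $y\in E$. Let $e$ be the least nonnegative integer, or the least positive integer, with $f^e(y)\in W$. Then the pullback of $W$ of order $e$ containing $y$ has criticality at most $b$.*

*(c) Suppose the orbit of $x\in E$ visits $V$ infinitely often, with unbounded gaps. Then $x$ lies in pullbacks of $V$ of arbitrarily large order and criticality at most $2b$.*

*Proof.* For (a), apply $f^n$, where $n$ is the smaller order.

For (b), let $W_i\ni f^i(y)$ be the pullback of order $e-i$. If $W_i$ meets $W_j$ with $i<j<e$, then $W_i\subset W_j$. Hence $f^{i+e-j}(y)\in W$, contradicting the choice of $e$. So $W_0,\dots,W_{e-1}$ are disjoint.

For (c), there are arbitrarily large $k$ such that some point of the orbit needs exactly $k$ steps to enter $V$. Let $W$ be the corresponding pullback of order $k$. Apply (b) to this entry, and then to the first entry of $x$ into $W$. ∎

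Call $x\in J$ *conical* if there are $r>0$, $m<\infty$ and infinitely many $n$ such that the order $n$ pullback of $B(f^n(x),r)$ containing $x$ has criticality at most $m$. The next lemma is standard.

**Lemma 2.2.** *The set of conical points has zero area.*

*Proof.* Choose $\varepsilon_1>0$ so that a set of diameter at most $\varepsilon_1$ contains at most one critical value. A simply connected domain of this size has simply connected preimage components.

Fix two disjoint cycles of period at least three. Decrease $r$ so that every disk of radius $r$ misses one of them. Pullbacks of the disk also miss that cycle, so their hyperbolic metrics dominate a fixed multiple of the spherical metric.

Under a Blaschke product of degree $D$, the preimage of $\{|w|<\theta\}$ is covered by $D$ pseudo-hyperbolic disks of radius $\theta^{1/D}$. Thus there is $\theta=\theta(m)\in(0,1)$ with the following property. If a pullback of $B(z,r')$, $r'\le r$, is simply connected and has degree at most $d^m$, then the $J$-pullbacks of $B(z,\theta r')$ of the same order inside it are simply connected and have diameter at most $\varepsilon_1$.

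Now pull back along the orbit of a conical point $x$. Multiply the radius by $\theta$ before each critical step, and once more at the end. For infinitely many $n$ we obtain a simply connected pullback $W_n\ni x$ of $B(f^n(x),\theta^{m+1}r)$, of degree at most $d^m$.

Let $\varphi_n:(\mathbb D,0)\to(W_n,x)$ be Riemann maps. Since $x\in J$, Koebe's theorem gives $\varphi_n'(0)\to0$. The maps $f^n\circ\varphi_n$ are proper, have bounded degree, and send $0$ to the center of the target disk. A subsequence therefore converges to a nonconstant map, which sends some closed disk $\Delta\subset\mathbb D$ into $\mathcal F$. Then $\varphi_n(\Delta)\subset\mathcal F$ for large $n$ in this subsequence. By Koebe distortion, $x$ is not a density point of $J$. ∎

## 3. Reduction to minimal blocks

Let $\Sigma$ be the union of the attracting cycles, the parabolic cycles and the closures of the rotation domains. The iterates of any compact subset of $\mathcal F$ tend uniformly to $\Sigma$. The set $\Sigma$ meets only finitely many Julia components, and all of these are periodic. Put $J_\eta=\{z:\operatorname{dist}(z,J)<\eta\}$.

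**Lemma 3.1.** *Let $K$ be a Julia component disjoint from $\Sigma$, and let $\eta>0$. Then $K$ has arbitrarily small connected nice neighborhoods $V$ such that:*

1. *$\partial V\subset\mathcal F$ and $\overline V\cap\Sigma=\emptyset$;*
2. *$\widehat{\mathbb C}\setminus V$ has finitely many components, none of which is a point;*
3. *all pullbacks of $V$ lie in $J_\eta$.*

*Proof.* The closure of the component of $J_\eta$ containing $K$ decreases to $K$ as $\eta\to0$. Decrease $\eta$ so that this closure misses $\Sigma$ and lies in the prescribed neighborhood of $K$.

Cover $\widehat{\mathbb C}\setminus J_\eta$ by finitely many closed disks in $\mathcal F$. Let $\Gamma$ be the closure of the union of these disks and all their forward images. Let $V$ be the component of $\widehat{\mathbb C}\setminus\Gamma$ containing $K$.

All pullbacks of $V$ miss $\Gamma\supset\partial V$. This gives niceness and (3). Only finitely many images of the disks meet $\overline V$. They are nondegenerate continua in $\mathcal F\setminus V$, and they cover $\partial V$. This gives (1) and (2). ∎

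**Proposition 3.2.** *If $x\in J_w$ is not conical, then $\omega(x)$ lies in an aperiodic minimal block.*

*Proof.* The union $X$ of the components meeting $\omega(x)$ is a block. Let $X'\subset X$ be a minimal block.

Suppose $X'\ne X$. If all components of $X\setminus X'$ met $\Sigma$, then $X\setminus X'$ would be a finite union of cycles of components. This would split $\omega(x)$ into two disjoint nonempty compact forward invariant sets. That is impossible for an $\omega$-limit set, since the orbit eventually cannot pass from near one set to near the other.

So some component $K\subset X\setminus X'$ misses $\Sigma$. Take $V\supset K$ from Lemma 3.1 with $\overline V\cap X'=\emptyset$. The orbit of $x$ visits $V$ infinitely often. The gaps are unbounded, because the orbit also accumulates on $X'$. Since $J\cap V$ is compact in $V$, Lemma 2.1(c) shows that $x$ is conical. This contradiction proves $X=X'$.

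Suppose next that $X$ is a cycle of components, of period $p$. Put $g=f^p$. Then $g^k(x)$ tends to a component $K=g(K)$.

Choose a forward invariant open set $O\subset\mathcal F$ that every Fatou orbit enters, consisting of finitely many disjoint attracting disks, attracting petals and rotation domains. The set $\widehat{\mathbb C}\setminus g^{-n}(O)$ has finitely many components. Let $Q_n$ be the one containing $K$. The continua $Q_n$ decrease to $K$, and each contains a neighborhood of $K$ in $J$.

Choose $n_0$ with $Q_{n_0}\cap g^{-1}(K)=K$. Choose $k_0$ with $g^k(x)\in Q_{n_0}$ for all $k\ge k_0$. Suppose all these points lie in $Q_n$, where $n\ge n_0$. The component of $\widehat{\mathbb C}\setminus g^{-n-1}(O)$ containing $g^k(x)$ lies in $Q_n$ and is mapped by $g$ onto $Q_n$. It therefore meets $g^{-1}(K)$, hence $K$, and so equals $Q_{n+1}$. By induction $g^{k_0}(x)\in K$, contradicting $x\in J_w$. ∎

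## 4. A nest of multiply connected pieces

In Sections 4–7 we fix an aperiodic minimal block $X$ and prove Theorem C.

Choose $\eta$ so small that $\overline{J_\eta}$ contains no pole, and no component of $J_\eta$ meeting $X$ contains a critical point outside $X$. Apply Lemma 3.1 to a component of $X$, obtaining a domain $V_*$. A *piece* is an $X$-pullback of $V_*$, and its *depth* is its order. Pieces have the following properties.

- They are nice and finitely connected, with no complementary component a point. Their boundaries lie in $\mathcal F$.
- Every critical point in a piece belongs to $X$.
- Orbits in $X$ visit any given piece with bounded gaps. Indeed, the points of $X$ that never enter it would otherwise form a smaller block, and compactness then bounds the entry times.
- The closures of the pieces containing $y\in X$ decrease to $K(y)$. Indeed, their intersection is a continuum of points that visit $\overline{V_*}$ infinitely often, so it lies in $J$.

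Let $W$ be a piece. For $y\in X$, let $\mathcal L_y(W)$ be the pullback of $W$ along the orbit of $y$ up to its first entry into $W$. Thus $\mathcal L_y(W)=W$ if $y\in W$. For $y\in X\cap W$, let $\mathcal R^n_y(W)$ be the pullback up to the $n$th return of $y$ to $W$. We call it an *$n$th return domain*. Its criticality as a pullback of $W$ is at most $nb$. By compactness of $X\cap W$, there are finitely many $n$th return domains. Put
$$r(W)=\min\{n\ge1:f^n(X\cap W)\cap W\ne\emptyset\}.$$
By aperiodicity, $r(W)\to\infty$ as $W$ decreases to a component of $X$.

**Lemma 4.1.** *There is $q_0$ such that every piece $W$ with $r(W)\ge q_0$ satisfies:*

*(a) its first return domains are compactly contained in $W$;*

*(b) $X\cap W$ is not contained in a single third return domain.*

*Proof.* (a) Suppose a return domain of order $q$ has a boundary point on $\partial W$. Mapping forward gives $f^q(\partial V_*)\cap\partial V_*\ne\emptyset$. By Lemma 3.1(1), this fails for large $q$.

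(b) Suppose otherwise. Let $U^{(1)}\supset U^{(2)}\supset U^{(3)}\supset X\cap W$ be the first three return domains. Put $q=r(W)$ and $F=f^q$. The pieces $U_i=f^i(U^{(1)})$, $1\le i\le q$, are disjoint. By minimality, the sets $X_i=f^i(X\cap W)$ cover $X$. Thus $X_i=X\cap U_i$ and $F(X_i)\subset X_i$.

Let $Z\ni\infty$ consist of one point from each complementary component of $V_*$. Consider only those $U_i$ that lie in $V_*$. If $q_0$ is large, there are more than $|Z|$ of them. Call a complementary component of a piece *occupied* if it meets $Z\cup X$.

*Step 1: some $U_i\subset V_*$ has at most two occupied complementary components.*

Otherwise each has at least two bounded occupied ones. We claim that a bounded occupied component $H$ containing $u$ of the $U_j$ contains at least $u+1$ points of $Z$.

For $u=0$, either $H$ meets $Z$, or $H$ meets $X\setminus V_*$. In the second case it contains a complementary component of $V_*$, so it again meets $Z$. For $u>0$, let $k\geq1$ be the number of outermost $U_j$ in $H$. Apply induction to their bounded occupied complementary components. These are disjoint and lie in $H$, so $|Z\cap H|\ge(u-k)+2k\geq u+1$.

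The same count in the whole plane contradicts the choice of $q_0$.

*Step 2: stabilization.*

Fix such an $i$, and put $Z_i=Z\cup(X\setminus X_i)$. For a piece $P$ with $X_i\subset P\subset U_i$, let $\sigma(P)$ be the partition of $Z_i$ by the complementary components of $P$. It has one or two classes, and becomes coarser as $P$ decreases. Among $f^i(U^{(1)})$, $f^i(U^{(2)})$, $f^i(U^{(3)})$ we therefore find consecutive pieces $P,P'$ with
$$X_i\subset P'\subset P\subset U_i,\qquad F(P')=P,\qquad\sigma(P')=\sigma(P).\tag{4.1}$$
We show that (4.1) then holds for a further pair $P',P''$.

Let $D$ be the union of $P$ and its unoccupied complementary components. Then $D\subset V_*$ and $D\cap X=X_i$. Let $D'$ be the component of $F^{-1}(D)$ containing $P'$. The sets $f^k(D')$, $0\le k<q$, lie in pieces. Hence the set $\mathcal C$ of critical values of $F|_{D'}$ lies in $X\cap D\subset P'$. Moreover $D'$ misses $Z_i$, because $D'\subset V_*$ and $F$ preserves each $X_j$.

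By (4.1), each complementary component of $P'$ contains at most one complementary component of $D$. So $D$ is obtained from a compact core of $P'$ containing $\mathcal C$ by attaching disks and collars. In particular,
$$\pi_1(P'\setminus\mathcal C)\longrightarrow\pi_1(D\setminus\mathcal C)$$
is onto. By covering theory, $P''=(F|_{D'})^{-1}(P')$ is connected, and $\pi_1(P'')\to\pi_1(D')$ is onto.

Thus $P''$ is a piece, and $X_i\subset P''\subset P'$. If $P'$ separates two points of $Z_i$, some loop in $P'$ is essential in the complement of these two points. This loop is homotopic in $D'$ to a loop in $P''$, so $P''$ separates them too. Hence $\sigma(P'')=\sigma(P')$.

By induction, $X_i$ lies in pieces of arbitrarily large depth. It is therefore a single Julia component, which is periodic. This is a contradiction. ∎

**Lemma 4.2.** *There are pieces $V_0\supset V_1\supset\cdots$, with $r(V_0)\ge q_0$, such that:*

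1. *$V_{j+1}$ is an $n$th return domain of $V_j$ for some $n\ge4$, and has criticality at most $8b$ as a pullback of $V_j$;*
2. *$\operatorname{depth}V_j-\operatorname{depth}V_0\le4r(V_j)$.*

*Proof.* Let $r(W)\ge q_0$. Take the least $k\ge0$ such that $X\cap W$ is not in a single $(k+1)$st return domain. By Lemma 4.1, $k\le2$. Let $W'$ be the $k$th return domain containing $X\cap W$, with $W'=W$ if $k=0$. Its order over $W$ is $k\,r(W)$. Also $r(W')=r(W)$, and $W'$ has at least two first return domains.

Every orbit in $X$ visits all these domains. Hence there is $y\in X\cap W'$ such that $y$ and its first return lie in different ones. Put $W^+=\mathcal R_y^2(W')$, and let $p$ be its order over $W'$. No point of $X\cap W^+$ is back in $W^+$ at its first return to $W'$. Consequently
$$r(W^+)\ge p\ge2r(W),\qquad \operatorname{depth}W^+-\operatorname{depth}W\le2p\le 2r(W^+).$$
The piece $W^+$ is a second, third or fourth return domain of $W$. Put $V_{j+1}=(V_j^+)^+$. This gives (1), and summing a geometric series gives (2). ∎

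We will use the following consequence twice. Let $j\ge M\ge1$, let $y\in X\cap V_j$, and put $A=\mathcal R_y^4(V_j)$. Let $g:V_j\to V_{j-M}$ be the iterate of $f$ given by the nest. By (2), its order is at most the fourth return time of $y$. Hence $g(A)$ is a pullback of $V_j$, and
$$\begin{gathered}g(A)\subset\mathcal L_{g(y)}(V_j),\\ g\text{ has criticality }\le8bM\text{ on }V_j\text{ and }\le4b\text{ on }A.\end{gathered}\tag{4.2}$$

## 5. Hyperbolic geometry of pieces

Write $\rho_W$ for the hyperbolic density of curvature $-1$, $d_W$ for the hyperbolic distance, and $B_W(z,R)$ for hyperbolic balls. Write $G_W$ for the Green function, with singularity $-\log|z-w|$. Constants $c,C>0$ depend only on $f$, $X$ and $V_*$, unless indicated otherwise.

Fix $\varepsilon>0$ such that:

- closed disks of radius $3\varepsilon$ centered in $J_\eta$ contain no pole;
- every complementary component of $V_*$ has diameter greater than $3\varepsilon$;
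- $\operatorname{dist}(X\cap V_*,\partial V_*)>\varepsilon$.

All pieces lie in a fixed bounded disk. We can therefore fix $s\in(0,1]$ such that $d_W(z,w)\le s$ implies $|z-w|\le\varepsilon$, for every piece $W$.

Call a domain $N\subset W$ *small in $W$* if $\operatorname{diam}f^i(N)\le3\varepsilon$ for $0\le i\le\operatorname{depth}W$.

**Lemma 5.1.** *If $N$ is small in $W$, then $N$ lies in a simply connected subdomain of $W$. If $k\le\operatorname{depth}W$ and $f^k$ has criticality $m$ on $W$, then $f^k$ is at most $d^m$-to-one on $N$.*

*Proof.* Let $n$ be the depth of $W$. Let $\gamma\subset N$ be a Jordan curve with interior $\Delta$. By induction and the maximum principle, for $i\le n$ the set $f^i(\overline\Delta)$ lies in the convex hull of $f^i(\gamma)$, and so contains no pole.

The open set $f^n(\Delta)$ has diameter at most $3\varepsilon$ and boundary in $V_*$. If it met a complementary component of $V_*$, it would contain that component, which is too large. Thus $f^n(\Delta)\subset V_*$, and $\Delta\subset W$. Adding all such interiors to $N$ gives the required subdomain.

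Apply this to $f^{i+1}(N)\subset f^{i+1}(W)$. It follows that $f$ is injective on $f^i(N)$ whenever $f^i(W)$ contains no critical point. ∎

By the Schwarz lemma, every ball $B_W(z,s)$ is small in $W$. So the injectivity radius of every piece is at least $s$. In particular, round annuli in $W$ that separate its complement have uniformly bounded modulus. By Pommerenke's characterization of uniformly perfect sets [Po], logarithmic capacity satisfies
$$\operatorname{cap}\big(\overline{B(p,r)}\setminus W\big)\ge cr\qquad(p\in\mathbb C\setminus W,\ r>0).\tag{5.1}$$

**Lemma 5.2.** *Put $\delta_W(w)=\operatorname{dist}(w,\partial W)$. For every piece $W$,*
$$G_W(z,w)\le\log\Big(1+\frac{\delta_W(w)}{|z-w|}\Big)+C.\tag{5.2}$$
*For every $\kappa>0$ there is $R$, independent of $W$, such that $G_W(z,w)>\kappa$ implies $d_W(z,w)<R$.*

*Proof.* The map $z\mapsto\delta_W(w)/(z-w)$ sends the complement of $W$ into $\overline{\mathbb D}$. By (5.1), the image has capacity bounded below. This gives (5.2).

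Extend $G_W(\cdot,w)$ by zero, so that it is subharmonic away from $w$. Let $m(r)$ be its maximum on $|z-w|\ge r$. For a uniform constant $\Lambda$ and all $r\ge\delta_W(w)$, the annulus $2r\le|z-w|\le \Lambda r$ contains a point outside $W$. By (5.1) and the usual harmonic measure estimate, $m(2\Lambda r)\le(1-c)m(r)$. So $G_W(z,w)\to0$ uniformly as $|z-w|/\delta_W(w)\to\infty$.

By symmetry, $G_W(z,w)>\kappa$ therefore implies
$$|z-w|\le C_\kappa\min\{\delta_W(z),\delta_W(w)\}.$$
This also gives $\delta_W(z)\ge\delta_W(w)/(1+C_\kappa)$. Hence $\{G_W(\cdot,w)>\kappa\}$ is covered by a bounded number of hyperbolic unit balls. This set is connected by the maximum principle, so its hyperbolic diameter is bounded. ∎

For a piece $W$ of positive depth, let $\nu_W$ be the measure on $W$ with density
$$\frac1{2\pi}\big(\rho_W^2-(f^*\rho_{f(W)})^2\big)\ge0.$$
It vanishes if $W$ contains no critical point. Let $u_W=\int G_W(\cdot,w)\,d\nu_W(w)$.

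**Lemma 5.3.** *There is a constant $C_1$ such that*
$$u_W\le\sum_{\xi}G_W(\cdot,\xi),\qquad\nu_W(W)\le b,\qquad u_W\le C_1,$$
*where $\xi$ runs over the critical points of $f$ in $W$, with multiplicity.*

*Proof.* The function $\ell=\log(\rho_W/f^*\rho_{f(W)})$ is nonnegative, and it tends to zero at $\partial W$. To see the latter, map both pieces conformally onto domains with analytic boundary. The proper map $f$ then extends across the boundary without critical points there.

The function $\sum_\xi G_W(\cdot,\xi)-\ell$ has removable singularities, zero boundary values, and Laplacian $-2\pi\nu_W$. It therefore equals $u_W$, which proves the first inequality. Integrating this inequality against the Green equilibrium measures of a compact exhaustion of $W$ gives the second.

On $B(z,\delta_W(z)/2)$ we have $\Delta u_W\ge-\rho_W^2\ge-16/\delta_W(z)^2$. Thus $u_W(z)$ exceeds the mean of $u_W$ on the boundary circle by at most $1$. That mean is uniformly bounded, by the first inequality and (5.2). ∎

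## 6. Uniform contraction

For pieces $Q\Subset P$, let $T_{P,Q}\geq 0$ be the solution of
$$\Delta T_{P,Q}=-\rho_P^2\ \text{ in }Q,\qquad T_{P,Q}=0\ \text{ on }\partial Q.$$
Put $\tau(P,Q)=\max T_{P,Q}$. This quantity increases with $Q$.

**Lemma 6.1.** *For every $R$ there is $t$ with the following property. If $\tau(P,Q)\ge t$ and $T_{P,Q}$ attains its maximum at $z$, then $B_P(z,R)\subset Q$.*

*Proof.* Write $\tau=\tau(P,Q)$, and extend $T=T_{P,Q}$ by zero. Let $\pi:(\mathbb D,0)\to(P,z)$ be a universal covering, and put
$$v(w)=\tau-T(\pi(w))+\log(1-|w|^2).$$
This function is harmonic on $\pi^{-1}(Q)$. It is at most the superharmonic function $\tau+\log(1-|w|^2)$, with equality off $\pi^{-1}(Q)$. Hence $v$ is superharmonic. Also $v(0)=0$.

On $B_{\mathbb D}(0,R+2)$ we have $v+C(R)\ge0$, and $v+C(R)\ge\tau$ at points outside $\pi^{-1}(Q)$. Suppose that $B_P(z,R)\not\subset Q$. By (5.1) for $Q$, injectivity of $\pi$ on balls of radius $s$, and Koebe distortion, the set
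$$\overline{B_{\mathbb D}(0,R+1)}\setminus\pi^{-1}(Q)$$
has capacity at least $c(R)$. Its harmonic measure from $0$ in $B_{\mathbb D}(0,R+2)$ is then at least $c'(R)>0$. Hence $C(R)\ge c'(R)\tau$, which bounds $\tau$. ∎

**Lemma 6.2.** *Suppose that $P$ has positive depth. The difference*
$$\tau(P,Q)-\tau(f(P),f(Q))$$
*lies in $[0,C_1]$, and is zero if $P$ contains no critical point. For every $\kappa>0$ there is $t(\kappa)$ such that the difference is at most $\kappa$ whenever $Q$ contains no critical point and $\tau(P,Q)\ge t(\kappa)$.*

*Proof.* Comparing Laplacians and boundary values gives
$$0\le T_{P,Q}-T_{f(P),f(Q)}\circ f=\int_QG_Q(\cdot,w)\,d\nu_P(w)\le u_P.$$
With Lemma 5.3, this proves the first two statements.

For the last, evaluate at a maximum point $z$ of $T_{P,Q}$. If $\tau(P,Q)$ is large, Lemma 6.1 shows that all critical points in $P$ are hyperbolically far from $z$. Lemmas 5.2 and 5.3 then give $u_P(z)\le\kappa$. ∎

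**Lemma 6.3.**

*(a) On $Q$ we have $\rho_P^2\le(1-e^{-\tau(P,Q)})\rho_Q^2$.*

*(b) (Series law.) There is $t_*$ such that, for pieces $S\Subset Q\Subset P$ with $\tau(P,Q)\le t$ and $\tau(Q,S)\le t$,*
$$\tau(P,S)\le\max\{t_*,\,t-\tfrac12\}.$$

*Proof.* Fix a base point $z$, and take universal coverings $\pi_P,\pi_Q$ sending $0$ to $z$. Let $\varphi:(\mathbb D,0)\to(\mathbb D,0)$ lift the inclusion $Q\subset P$. The function
$$H_{P,Q}=T_{P,Q}\circ\pi_Q-\log(1-|\varphi|^2)$$
is harmonic, and $H_{P,Q}(0)=T_{P,Q}(z)$. Since $T_{P,Q}\ge0$, we have $|\varphi|^2+e^{-H_{P,Q}}\le1$. So the subharmonic function $|\varphi(w)/w|^2+e^{-H_{P,Q}(w)}$ is at most $r^{-2}$ on $|w|=r$. Letting $r\to1$ gives
$$|\varphi(w)|^2\le|w|^2\big(1-e^{-H_{P,Q}(w)}\big).\tag{6.1}$$
As $|\varphi'(0)|=\rho_P(z)/\rho_Q(z)$, this proves (a).

For (b), take $z\in S$ and a universal covering $\pi_S$ sending $0$ to $z$. Let $\psi$ be the corresponding lift of $S\subset Q$. Put
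$$\alpha=1-|\psi|^2,\qquad\beta=e^{-H_{P,Q}\circ\psi},\qquad\gamma=1-|\varphi\circ\psi|^2.$$
By (6.1), $\gamma\ge\alpha+\beta-\alpha\beta\ge\max\{\alpha,\beta\}$. Hence $\gamma(1+\gamma)\ge\alpha+\beta\ge2\sqrt{\alpha\beta}$, and
$$\log\gamma+\gamma\ge\log2+\tfrac12(\log\alpha+\log\beta).\tag{6.2}$$
Here $\log\gamma=T_{P,S}\circ\pi_S-H_{P,S}$ and $\log\alpha\ge-H_{Q,S}$.

Average (6.2) over $|w|=r$, and let $r\to1$. The mean of $T_{P,S}\circ\pi_S$ tends to zero, since $T_{P,S}$ is bounded and almost all radial limits of $\pi_S$ lie on $\partial S$. The mean of $\gamma$ is at most $1-r^2|(\varphi\circ\psi)'(0)|^2$. We obtain
$$T_{P,S}(z)\le\tfrac12\big(T_{P,Q}(z)+T_{Q,S}(z)\big)-\log2+1-\frac{\rho_P(z)^2}{\rho_S(z)^2}.$$
Now let $z$ maximize $T_{P,S}$. If $B_P(z,R)\subset S$, the Schwarz lemma gives $\rho_P(z)/\rho_S(z)\ge\tanh(R/2)$. By Lemma 6.1, there is thus $t_*$ such that $\tau(P,S)>t_*$ implies
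$$1-\rho_P(z)^2/\rho_S(z)^2\le\log2-\tfrac12.$$
This proves (b). ∎

**Proposition 6.4.** *There is $\lambda<1$ such that, for all $y\in X$ and $i\ge0$,*
$$\rho_{\mathcal L_y(V_i)}\le\lambda\,\rho_{\mathcal L_y(V_{i+1})}\quad\text{on }\mathcal L_y(V_{i+1}).$$

*Proof.* Let $t_i$ be the maximum of $\tau(V_i,A)$ over the finitely many fourth return domains $A$ of $V_i$. The first entry map $\mathcal L_y(V_i)\to V_i$ has criticality at most $b$. By Lemma 4.2(1), it sends $\mathcal L_y(V_{i+1})$ into a fourth return domain. Lemma 6.2 gives
$$\tau\big(\mathcal L_y(V_i),\mathcal L_y(V_{i+1})\big)\le t_i+bC_1.\tag{6.3}$$
By Lemma 6.3(a), it suffices to bound the sequence $(t_i)$.

Fix an integer $k$ with $k/2\ge5bC_1+1$, and put $M=2^k$. Let $j\ge M$ and $\bar t=\max_{i<j}t_i$. Choose $A=\mathcal R_y^4(V_j)$ with $\tau(V_j,A)=t_j$, and let $g:V_j\to V_{j-M}$ be as in (4.2).

Consider the pieces $\mathcal L_{g(y)}(V_i)$ for $j-M\le i\le j$. The first is $V_{j-M}$, and the last contains $g(A)$. Starting from (6.3), apply the series law in $k$ rounds, halving the number of consecutive pairs each time. This gives
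$$\tau(V_{j-M},g(A))\le\max\{t_*,\ \bar t+bC_1-k/2\}.\tag{6.4}$$

Put $\kappa=1/(8bM)$, and suppose that $t_j\ge t(\kappa)+8bMC_1$. Follow the pair $(V_j,A)$ through the steps of $g$. By (4.2) and Lemma 6.2, its value of $\tau$ stays at least $t(\kappa)$. It drops by at most $C_1$ at each of the at most $4b$ steps that are critical for $A$. At the remaining steps it drops by at most $8bM\kappa=1$ in total. By (6.4),
$$t_j\le\tau(V_{j-M},g(A))+4bC_1+1\le\max\{t_*+4bC_1+1,\ \bar t\}.$$
So in every case $t_j$ is at most the larger of $\bar t$ and a constant independent of $j$. The sequence is bounded. ∎

## 7. Proof of Theorem C

Take $\varepsilon$ as in Section 5. In this section, a *stable continuum* means an $\varepsilon$-stable continuum meeting $X$, possibly a point.

Let $L$ be stable, and let $y\in L\cap X$. Whenever $f^n(y)\in V_*$, we have $f^n(L)\subset V_*$. So $L$ lies in every piece containing $y$, and $L\subset K(y)\subset X$.

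For a piece $W\supset L$, put
$$N_W=\{z\in W:d_W(z,L)<s\},\qquad a_W(L)=\int_{N_W}\rho_W^2.$$
Integrals are with respect to Euclidean area. The domain $N_W$ is small in $W$.

**An area estimate.** Let $g=f^p:W\to W'$ be a map between pieces, of criticality at most $m$. The density $\rho_W^2-(g^*\rho_{W'})^2$ is a telescoping sum of pullbacks of the densities of $2\pi\nu_{f^i(W)}$. At most $m$ terms are nonzero. By Lemmas 5.1 and 5.3, every measurable $E\subset N_W$ satisfies
$$\int_E\rho_W^2\le\int_E(g^*\rho_{W'})^2+2\pi bm\,d^m.\tag{7.1}$$
The set $g(N_W)$ lies in the hyperbolic $s$-neighborhood of $g(L)$. In particular,
$$a_W(L)\le d^m a_{W'}(g(L))+2\pi bm\,d^m.\tag{7.2}$$

**A length–area estimate.** For pieces $L\subset A\subset U$, we claim that
$$a_U(L)\le C+C\int_{N_A}\rho_U\rho_A.\tag{7.3}$$
Take a maximal $2s$-separated set $z_1,\dots,z_n$ in $L$, for the distance $d_U$. The balls $B_U(z_i,3s)$ cover $N_U$, so $a_U(L)\le Cn$. We may assume $n\ge2$.

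For $0<r<s$, the continuum $L$ meets the embedded circle $\partial B_U(z_i,r)$. The part of this circle in $N_A$ has $\rho_A$-length at least $r$. Indeed, either the whole circle lies in $N_A$, where $\rho_A\ge\rho_U$, or it contains an arc in $N_A$ from $L$ to $\partial N_A$. Integrating in $r$ gives
$$\int_{N_A\cap B_U(z_i,s)}\rho_U\rho_A\ge s^2/2.$$
The balls $B_U(z_i,s)$ are disjoint, so (7.3) follows.

**A uniform bound.** Let $w_j$ be the supremum of $a_{V_j}(L)$ over stable continua $L\subset V_j$. It is finite because $X\cap V_j$ is compact.

Let $j\ge M$, where $M$ will be chosen below. For such an $L$, choose $y\in L$, and put $A=\mathcal R^4_y(V_j)\supset L$. Applying (7.2) to the fourth return gives
$$a_A(L)\le C(w_j+1).\tag{7.4}$$
Let $g:V_j\to V_{j-M}$ be as in (4.2). Proposition 6.4 and the Schwarz lemma give $g^*\rho_{V_{j-M}}\le\lambda^M\rho_A$ on $A$. Apply (7.1) with $W=V_j$ and $E=N_A$:
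$$\int_{N_A}\rho_{V_j}^2\le\lambda^{2M}a_A(L)+C(M).$$
By (7.3) and the Cauchy–Schwarz inequality,
$$a_{V_j}(L)\le C+C\lambda^Ma_A(L)+C'(M)\,a_A(L)^{1/2}.$$
Using (7.4) and taking the supremum over $L$, we get
$$w_j\le C+C\lambda^M(w_j+1)+C''(M)(w_j+1)^{1/2}.$$
Here $C$ is independent of $M$ and $j$. Choosing $M$ with $C\lambda^M\le\frac12$ shows that $(w_j)$ is bounded.

**Conclusion.** Suppose that a stable continuum $L$ is not a point. Choose $y\in L$, and put $W_j=\mathcal L_y(V_j)$. By (7.2), the numbers $a_{W_j}(L)$ are bounded. By Proposition 6.4, the hyperbolic diameter of $L$ in $W_j$ tends to infinity. Hence the number of disjoint embedded balls of radius $s$ that fit in $N_{W_j}$ tends to infinity, and so does $a_{W_j}(L)$. This contradiction proves Theorem C. ∎

## 8. Polynomial models

Fix a non-conical point $x\in J_w$, and put $Y=\omega(x)$. By Proposition 3.2 and Theorem C, there is $\varepsilon>0$ such that every $\varepsilon$-stable continuum meeting $Y$ is a point. Decrease $\varepsilon$ so that:

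- a set of diameter at most $\varepsilon$ contains at most one critical value;
- every critical point within distance $2\varepsilon$ of $Y$ belongs to $Y$.

The sets $E_N=Y\cup\{f^k(x):k\ge N\}$ are compact and forward invariant, and they decrease to $Y$.

**Lemma 8.1.** *There is $\delta>0$ with the following property. For each $\delta'>0$ and all large $N$, every $E_N$-pullback of a domain of diameter at most $\delta$ has diameter at most $\varepsilon$, and has diameter at most $\delta'$ if its order is at least $N$.*

*Proof.* For each $\delta'>0$ there is $N(\delta')$ such that the following holds for $N\geq N(\delta')$:

> A continuum $L$ that meets $E_N$, and satisfies $\operatorname{diam}f^i(L)\le\varepsilon$ for $0\le i\le N$, has diameter less than $\delta'$.

Otherwise a Hausdorff limit would be a nondegenerate $\varepsilon$-stable continuum meeting $Y$.

Put $n_0=N(\varepsilon)$. Choose $\delta$ so that all $J$-pullbacks of order at most $n_0$, of domains of diameter at most $\delta$, have diameter at most $\varepsilon$. Suppose that some $E_{n_0}$-pullback of such a domain has diameter greater than $\varepsilon$. Take one of least order. Its order exceeds $n_0$, and it contains a path of diameter exactly $\varepsilon$ that meets $E_{n_0}$. This contradicts the choice of $n_0$.

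The last assertion follows by applying the statement above to paths in the pullback through a point of $E_N$. ∎

The Julia components meeting $Y$ may separate the sphere. The set $Y$ itself is much smaller.

**Proposition 8.2.** *The set $Y$ is totally disconnected.*

*Proof.* Suppose that $Y$ contains a nondegenerate continuum $L$. Choose a nonperiodic point $z_0\in L$ outside the grand orbits of the critical points. Let $Z$ consist of $z_0$ and those critical points in $Y$ whose strict forward orbits contain no critical point. Then $f^n(Z)\cap Z=\emptyset$ for all $n\ge1$. Since no critical point in $J$ is periodic, there is $\ell$ such that every critical point in $Y$ reaches $Z$ in at most $\ell$ steps.

Take $N$ from Lemma 8.1 for $\delta'=\delta/20$, so large that $E=E_N$ lies within distance $\varepsilon$ of $Y$. The point $f^N(x)\in E$ is not conical. Denote its orbit by $x_0,x_1,\dots$.

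*Step 1: a nice neighborhood of $Z$.*

For $z\in Z$ and $0<t\le5$, let $B_z(t)$ be the order $m$ pullback of $B(f^m(z),t\delta/10)$ containing $z$. Put $B(t)=\bigcup_zB_z(t)$. By Lemma 8.1, we can fix $m$ so large that:

- the sets $B_z(5)$ are disjoint;
- $L\not\subset B_{z_0}(5)$;
- $f^n(B(5))\cap B(5)=\emptyset$ for $1\le n<N$.

Let $W$ be an $E$-pullback of $B(5)$ of positive order that meets $B(5)$. Its order is at least $N$, so $\operatorname{diam}f^m(W)\le\delta/20$. Therefore
$$W\cap B_z(t)\ne\emptyset,\quad t\le4\quad\Longrightarrow\quad W\subset B_z(t+1).\tag{8.1}$$

Let $\mathcal W$ be the family of $E$-pullbacks of $B(4)$ of positive order. We claim that every connected finite union of members of $\mathcal W$ lies in an $E$-pullback of $B(5)$ of positive order.

Use induction on the number of members. Apply $f^n$, where $n\ge1$ is the least order that occurs. The image is a connected union of components of $B(4)$ and of fewer members of $\mathcal W$. Each component of the union of these latter members meets $B(4)$. By induction and (8.1), it lies in $B(5)$. So the whole image lies in $B(5)$, proving the claim.

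Let $V$ be the union of $B(1)$ and all components of $\bigcup\mathcal W$ that meet $B(1)$. By the claim and (8.1), $V\subset B(2)\Subset B(4)$. By construction,
$$\text{each member of }\mathcal W\text{ is contained in }V\text{ or disjoint from }V.\tag{8.2}$$
In particular, $V$ is $E$-nice.

*Step 2: the orbit $(x_i)$ visits $V$ with bounded gaps.*

It visits $V$ infinitely often, since $Z\subset Y\cap V$. Suppose the gaps are unbounded. By Lemma 2.1(c), there are arbitrarily large $n$ such that $x_0$ lies in an order $n$ pullback of $V$ of criticality at most $2b$.

Let $n'>n$ be the next visit to $V$. For $n\le i<n'$, let $W_i\ni x_i$ be the pullback of $B(4)$ of order $n'-i$. By (8.2), $W_n\subset V$, and $W_i\cap V=\emptyset$ for $n<i<n'$.

By Lemma 8.1, any critical point in $W_i$ belongs to $Y$. It therefore reaches $Z\subset V$ within $\ell$ steps. Hence $W_i$ contains no critical point for $n<i<n'-\ell$.

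The order $n'$ pullback of $B(4)$ containing $x_0$ thus has criticality at most $2b+\ell+1$. Since $x_{n'}\in B(2)\Subset B(4)$, the point $x_0$ is conical. This is a contradiction.

*Step 3: conclusion.*

By Step 2, each $y\in Y$ has a strict forward iterate in $\overline V\subset B(4)$. So $y$ lies in a member of $\mathcal W$, and (8.2) gives $y\notin\partial V$. But $L\subset Y$ is connected, meets $V$, and is not contained in $V$. This is a contradiction. ∎

Fix, independently of $x$, a countable family of smooth Jordan curves that is uniformly dense among parametrized Jordan curves in $\mathbb C$. A *box* is a restriction $F=f^n:D'\to D$ with the following properties.

1. $D$ is a finite union of Jordan domains with disjoint closures, bounded by curves of the family.
2. $D'\Subset D$ is a union of components of $f^{-n}(D)$. These are smooth Jordan domains with disjoint closures, and $f^n$ has no critical point on $\partial D'$.
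3. Each critical point of $F$ is a one-point component of the compact set
$$K_F=\{z:F^k(z)\in D'\text{ for all }k\ge0\}.$$

There are only countably many boxes.

**Lemma 8.3.** *Some iterate of $x$ lies in $K_F$ for some box $F$.*

*Proof.* By Proposition 8.2, we can cover $Y$ by a set $D$ as in (1), whose components meet $Y$ and have diameter at most $\delta$. Let $D'$ be the union of the $Y$-pullbacks of $D$ of order $n$. Then $Y\subset D'$, and Lemma 8.1 gives $D'\Subset D$ for large $n$.

All intermediate pullbacks have diameter at most $\varepsilon$, so each contains at most one critical value. By induction they are simply connected. Any critical point in their closures belongs to $Y$. So every critical point of $f^n$ in $\overline{D'}$ is mapped by $f^n$ into $Y\subset D$. This gives (2).

We have $Y\subset K_F$. A component of $K_F$ meeting $Y$ lies in $Y$-pullbacks of $D$ of arbitrarily large order, so it is a point. The components of $K_F$ that map into it are points too. This gives (3).

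Finally, the orbit of $x$ eventually stays in the neighborhood $D'$ of $Y$. ∎

The next lemma is a version of Douady–Hubbard straightening [DH].

**Lemma 8.4.** *Let $F$ be a box such that $K_F$ has more than one point. Then there are a polynomial $P$ with Cantor Julia set and a quasiconformal homeomorphism $h$ of the sphere such that $h(K_F)\subset J(P)$ and $h\circ F=P\circ h$ on $K_F$.*

*Proof.* Let $U_i$ be the components of $D'$, let $m_i=\deg F|_{U_i}$, and put $m=\sum m_i$. Then $m\ge2$, since otherwise $K_F$ would have at most one point. Choose $\Delta=\{|z|<R\}\Supset D$ with $R>1$. Choose smooth Jordan domains $U_i\Subset U_i^+\Subset D$ with disjoint closures. We extend $F$ to a quasiregular map $\Phi$ of the sphere as follows.

On $\overline{U_i^+}\setminus U_i$, let $\Phi$ be a smooth covering of degree $m_i$ onto $\overline\Delta\setminus F(U_i)$. The preimages of the other components of $\overline D$ are finitely many disjoint closed disks in the interior of this annulus. After precomposing with a diffeomorphism supported in that interior, we may assume that $\Phi$ is holomorphic on these disks.

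Outside $\Delta$, put $\Phi(z)=z^m$. On $\overline\Delta\setminus\bigcup U_i^+$, interpolate by a quasiregular branched covering onto $\{R\le|z|\le R^m\}$. A model for this covering is the polynomial $\prod(z-a_i)^{m_i}$, with distinct $a_i$, between a small and a large level set of its modulus.

The map $\Phi$ is holomorphic on $\Phi^{-1}(D)$ and outside $\Delta$. A point of $\bigcup U_i^+$ outside $\Phi^{-1}(D)$ maps into $\Delta\setminus D$, and then leaves $\Delta$ permanently. So every orbit passes through the non-holomorphic region a bounded number of times. The measurable Riemann mapping theorem gives a quasiconformal $h$ such that $P=h\circ\Phi\circ h^{-1}$ is a polynomial.

Let $K_\Phi$ be the set of points with bounded $\Phi$-orbit. Then $K_\Phi\subset\Phi^{-1}(D)$, and each $U_i$ is a component of $\Phi^{-1}(D)$. Hence a component of $K_\Phi$ that meets $K_F$ has all its iterates in $D'$, and so lies in $K_F$.

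The only branch points of $\Phi$ in $K_\Phi$ are the critical points of $F$. By (3), every critical component of the filled Julia set of $P$ is a point. Such a component is not periodic, because a periodic critical point is interior to the filled Julia set. The lemma now follows from (I). ∎

## 9. Proofs of the main results

**Theorem B.** By Lemma 2.2, almost every point of $J_w$ is non-conical. By Lemma 8.3, each such point has an iterate in one of the countably many sets $K_F$. Those $K_F$ that are single points account for only countably many points of $J_w$. Apply Lemma 8.4 to the others. ∎

**Theorem A.** Suppose the support $A$ of an invariant line field meets $J_w$ in positive area. By Theorem B, $A\cap K_i$ has positive area for some $i$.

The map $h_i$ and its inverse preserve null sets, and $h_i$ has an invertible derivative almost everywhere. So $Dh_i$ transports the line field to the set $h_i(A\cap K_i)\subset J(P_i)$, which has positive area and is forward invariant. Differentiating the conjugacy at density points of $K_i$ shows that $DP_i$ preserves the transported field.

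Extend this field by pullback to the union of all preimages of that set. The result is an invariant line field for $P_i$, contradicting (II). ∎

**Corollary 1.** There are countably many periodic components, since each contains a periodic point by (III). By hypothesis, $J\setminus J_w$ then has zero area, and Theorem A gives the first statement. A structurally stable map without invariant line fields is hyperbolic, by the dimension formula of [McS], as in the proof of Theorem 2 of [YZ]. ∎

**Corollary 2.** Suppose that $J$ is disconnected and carries an invariant line field. By Theorem A, its support meets some periodic component $K$ in positive area. Transport the field by the conjugacy in (III), as in the proof of Theorem A. This gives an invariant line field for a rational map whose Julia set $h(K)$ is connected and nowhere dense. Such a map is not a Lattès map. ∎

**Corollary 3.** One implication follows from Theorem B, because quasiconformal maps and their inverses preserve null sets. The other holds because $J\setminus J_w$ is countable when $J$ is a Cantor set. ∎
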